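# Asymptotics of the partition function for Coulomb, Riesz and logarithmic gases at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles in $\mathbb R^d$ at inverse temperature $\beta$, with pair interaction $|x|^{-s}$, $0<s<d$, or $-\log|x|$ (the case $s=0$). We prove that the free energy has an asymptotic expansion to all orders around the thermal equilibrium measure. Its terms are explicit: a Debye–Hückel determinant followed by screened Mayer graphs. For $s\ge d-2$, the remainder per particle is controlled by the coupling parameter alone, uniformly in $N$ and in the confining potential.

When $N\beta$ is fixed, this gives a complete large-$N$ expansion for every $d$ and $s$. It is a power series in $1/N$ for logarithmic gases, including the planar Coulomb gas, and a series in powers and logarithms otherwise. For $s\geq d-2$ it gives the free energy up to any power of $1/N$ when $N^{-1}\le\beta\le N^{-s/d-\delta}$. For three-dimensional jellium it gives a complete expansion in the plasma parameter, starting with the laws of Debye–Hückel and Abe.

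The proof uses loop equations that insert particles, together with a pointwise exponential bound on the electric potential derived from the maximum principle.

## 1 Introduction

### 1.1 Setting of the problem

Fix $d\ge1$ and $0\le s<d$. Let $g(x)=|x|^{-s}$ if $s>0$ and $g(x)=-\log|x|$ if $s=0$. The Coulomb gas is the case $s=d-2$. With $\theta=N\beta$, we study
$$\mathcal Z_N[V]=\int_{(\mathbb R^d)^N}\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\theta\sum_iV(x_i)\Big)\,dx .$$

For $d=1$, $s=0$ and fixed $\theta$, Dworaczek Guera [DG] expanded $\log\mathcal Z_N$ to all orders when $V$ is a smooth bounded perturbation of the Gaussian potential. That paper raises three problems: general potentials; Coulomb, Riesz and planar logarithmic interactions; and temperatures for which $\theta$ grows with $N$. We address all three with one theorem.

The *thermal equilibrium measure* $\mu_\theta=\rho_\theta\,dx$ is the unique probability measure minimizing
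$$\mathcal E_\theta(\mu)=\theta\int V d\mu+\frac\theta2\iint g(x-y)\,d\mu\, d\mu+\int\rho\log\rho .$$
Its density is continuous and satisfies (see [Lam], [Ser2, §2.5])
$$\log\rho_\theta+\theta(V+g*\rho_\theta)=\lambda_\theta\in\mathbb R.\tag{1.1}$$
Eliminating $V$ by (1.1) gives $\mathcal Z_N[V]=e^{-N\mathcal E_\theta(\mu_\theta)}K_N[\mu_\theta]$. Here, for a probability measure $\mu$ and $n=N\mu$,
$$K_N[\mu]=\int e^{-\beta F_N}d\mu^{\otimes N},\qquad F_N=\sum_{i<j}g(x_i-x_j)-\sum_i g*n(x_i)+\frac12\iint g(x-y)\,dn\,dn .$$
This is the partition function of a gas in the neutralizing background $n$. We expand it for a general $\mu$.

### 1.2 Assumptions

**Assumptions 1.1.** The potential $V$ is continuous, and $V(x)\ge|x|^a$ for some $a>0$ and all large $|x|$.

Choose a length $r>0$ and make the Ewald splitting $\beta g=v+w$, where
$$w(x)=\beta c_s\int_{r^{-2}}^\infty e^{-t|x|^2}t^{s/2-1}dt,\qquad c_s=1/\Gamma(s/2)\ \ (s>0),\quad c_0=1/2 .$$
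Then $v$ is smooth, $w\ge0$, and $\int w$ is a constant times $\beta r^{d-s}$.

**Assumptions 1.2.** The measure $\mu$ has a bounded density $\rho$. Its support $\Sigma$ is compact if $s=0$. Moreover, one of the following holds:

- (a) $s\ge d-2$;
- (b) $s<d-2$, $r\le1$ and $\theta+\|\rho\|_\infty+\int|x|\,d\mu\le\Lambda$.

No regularity or lower bound is required of $\rho$. The small parameter is
$$\varepsilon=\kappa+\frac1N,\qquad \kappa=\max\Big\{\sup_{x,y\in\Sigma}\big(v(0)-v(x-y)\big),\ N\|\rho\|_\infty\int w\Big\}.$$
For $s>0$ and $r=(N\|\rho\|_\infty)^{-1/d}$, one has $\kappa\lesssim\beta(N\|\rho\|_\infty)^{s/d}$. This is the usual coupling constant of the plasma.

### 1.3 Main results

Set
$$f=e^{-w}-1,\qquad b=w*n,\qquad u(x,y)=\iint v(x'-y')\,d(\delta_x-\mu)(x')\,d(\delta_y-\mu)(y').$$
Let $\mathsf U$ be the operator with kernel $u$ on $L^2(n)$. It is nonnegative and trace class. The *screened potential* is
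$$\mathsf S=\mathsf S_0+1/N,\qquad \mathsf S_0(\cdot,y)=(1+\mathsf U)^{-1}u(\cdot,y).$$

**Definition 1.3.** A *graph* $G$ has $m$ labelled vertices and possibly some additional vertices called *roots*. It carries three kinds of objects, with the following weights.

- *Lines*, which may be multiple or loops. A set of $j$ lines between distinct vertices at $x,y$ has weight $(-\mathsf S(x,y))^j/j!$. A set of $j$ loops at $x$ has weight $(-\mathsf S(x,x)/2)^j/j!$.
- *Bonds*, at most one per pair of distinct vertices, of weight $f(x-y)$.
- *Marks*. A set of $k$ marks at $x$ has weight $b(x)^k/k!$.

Every non-root vertex with no bond and no mark must meet at least three half-lines. An unrooted graph must be connected. In a rooted graph, every component must contain a root.

The *amplitude* $\mathcal A(G)$ is $1/m!$ times the integral of the product of the weights against $n^{\otimes m}$. A *cluster* is a connected component for the bonds alone. If $c$ clusters contain no root, set
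$$\operatorname{ord}G=\#\text{lines}+\#\text{marks}+m-2c+\mathbf 1_{G\text{ unrooted}} .$$

There are finitely many graphs of each order. We shall see that $\mathcal A(G)$ is $O(\varepsilon^{\operatorname{ord}G})$ for rooted graphs and $O(N\varepsilon^{\operatorname{ord}G})$ for unrooted ones.

In the next two theorems, Assumptions 1.2 hold and $\varepsilon\le\varepsilon_0$. In case (a), $\varepsilon_0$ and the implicit constants depend only on $L$ and $p$. In case (b) they also depend on $d,s,\Lambda$.

**Theorem 1.4 (Correlation functions).** *Let $R_p$ be the density, with respect to $n^{\otimes p}$, of the $p$-point correlation measure of the gas. For every $L$, uniformly on $\Sigma^p$,*
$$\boxed{R_p(y_1,\dots,y_p)=\sum_{G\text{ rooted at }y_1,\dots,y_p,\ \operatorname{ord}G\le L}\mathcal A(G)+O(\varepsilon^{L+1}).}$$

**Theorem 1.5 (Partition function).** *For every $L$,*
$$\boxed{\log K_N[\mu]=\mathcal D+\sum_{G\text{ unrooted},\ \operatorname{ord}G\le L}\mathcal A(G)+O(N\varepsilon^{L+1}),}$$
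*where*
$$\mathcal D=\frac N2v(0)-\frac12\log\det(1+\mathsf U)-\frac12\int b\,dn+\log\frac{N!\,e^N}{N^N\sqrt{2\pi N}} .$$

The first application concerns temperatures that depend on $N$.

**Corollary 1.6 (Intermediate temperatures).** *Let $s\ge d-2$, let $V\in\mathcal C^2$ satisfy Assumptions 1.1, and let $\theta\geq\theta_0>0$. Take $r=N^{-1/d}$ and $\mu=\mu_\theta$, conditioned on the ball of radius $N^{3/a}$ if $s=0$. Then $\log\mathcal Z_N[V]+N\mathcal E_\theta(\mu_\theta)$ has the expansion of Theorem 1.5, with*
$$\varepsilon\lesssim\beta N^{s/d}\quad(s>0),\qquad \varepsilon\lesssim\beta\log N\quad(s=0).$$
*In particular, if $\beta\le N^{-s/d-\delta}$ with $\delta>0$, finitely many graphs give $\log\mathcal Z_N[V]$ up to any prescribed power of $1/N$.*

Nothing is assumed about the support of the usual equilibrium measure, the number of its components, or off-criticality.

For fixed $\theta$ and $s=0$, let $\mathsf K$ be the kernel
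$$\mathsf K(x,y)=\theta\Big(g(x-y)-g*\mu_\theta(x)-g*\mu_\theta(y)+\iint g\,d\mu_\theta\,d\mu_\theta\Big)$$
on $L^2(\mu_\theta)$, with the convention $g(0)=0$ on the diagonal. Let $\mathsf s$ be the constant $1$ plus the kernel of $\mathsf K-\mathsf K^2(1+\mathsf K)^{-1}$.

**Theorem 1.7 (High temperature).** *Fix $d\geq 1$ and $\theta>0$, and let $V$ satisfy Assumptions 1.1.*

*(i) If $s=0$, then for every $K$,*
$$\boxed{\log\mathcal Z_N[V]=-N\mathcal E_\theta(\mu_\theta)+\sum_{k=0}^Kc_kN^{-k}+O(N^{-K-1}).}$$
*Here $c_0=\frac\theta2\iint g\,d\mu_\theta d\mu_\theta-\frac12\log\det_2(1+\mathsf K)$. For $k\ge1$, $c_k$ is $B_{k+1}/(k(k+1))$ plus the amplitudes of all unrooted graphs with no bond, no mark, and $k$ more lines than vertices, computed with $(\mathsf s,\mu_\theta)$ in place of $(\mathsf S,n)$. The $B_j$ are the Bernoulli numbers. For instance, integrating against $\mu_\theta$,*
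$$c_1=\frac1{12}-\frac1{12}\iint\mathsf s(x,y)^3+\frac18\int\mathsf s(x,x)^2-\frac18\iint\mathsf s(x,x)\mathsf s(x,y)\mathsf s(y,y).$$

*(ii) If $0<s<d$ and $e^{-\theta V}$ is a Schwartz function, there are polynomials $Q_\gamma$ such that, for every $K$,*
$$\boxed{\log\mathcal Z_N[V]=-N\mathcal E_\theta(\mu_\theta)+\sum_{-1<\gamma\le K}N^{-\gamma}Q_\gamma(\log N)+o(N^{-K}).}$$
*The sum is finite and $\gamma\in\mathbb Z+s^{-1}\mathbb Z$. For the three-dimensional Coulomb gas, only integer powers occur.*

Finally, let $d=3$ and $s=1$, and let $n$ have constant density $n_0$ on a ball. Lieb and Narnhofer [LN] proved that $\mathfrak f=-\lim_N N^{-1}\log K_N$ exists at fixed $\beta$ and $n_0$. By scaling, it depends only on the plasma parameter $\ell=\sqrt{4\pi\beta^3n_0}$.

**Theorem 1.8 (Jellium).** *There are polynomials $Q_k$ such that $\mathfrak f=\sum_{k=1}^K\ell^kQ_k(\log\ell)+o(\ell^K)$ as $\ell\to0$, for every $K$. With $\gamma_E$ denoting Euler's constant,*
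$$\boxed{\mathfrak f=-\frac\ell3-\frac{\ell^2}{12}\Big(\log3\ell+2\gamma_E-\frac{11}6\Big)+O(\ell^3|\log\ell|^C).}$$

### 1.4 Connection with the literature and motivations

**The one-dimensional log-gas.** Complete expansions at fixed $\beta$ are due to Borot and Guionnet [BG1, BG2]. After [DG], Dworaczek Guera, Lambert and Peilen [DLP] treated intermediate temperatures for analytic, one-cut, off-critical potentials. They expand around the usual equilibrium measure.

**Coulomb and Riesz gases.** At fixed coupling, the term of order $N$ is identified in [LS], with error rates for Coulomb gases in [AS, Ser1]. At fixed $\theta$, bounds on $K_N$ appear in [DJ, WZ].

The closest result is that of Delgadino, Gvalani and Rosenzweig [DGR]. For $s<d/2$ they identify the constant term. Their error is $N^{-c}$ for $s=0$ and a negative power of $\log N$ for $s>0$, and they expect the rate $1/N$ for $s=0$. Theorem 1.7 confirms this rate for confined gases, gives all further terms, and includes $s\ge d/2$. For regular mean-field functionals, higher-order Laplace expansions were obtained in [AL].

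**Debye–Hückel theory.** Formal expansions in screened graphs go back to [DH, May, Mee, Abe], and the second term of Theorem 1.8 was computed by Abe. Brydges and Federbush [BF] and Imbrie [Imb] proved screening for dilute homogeneous systems by cluster expansions. Kennedy [Ken] proved the limiting law for charge-symmetric systems. Boursier and Leblé [BL] recently established a fluid phase and Debye–Hückel asymptotics of correlations in the plane. We know of no earlier proof that the graph series is asymptotic to all orders for point charges in a general background.

**Origin of the tools.** Lemma 2.1 is a form of the classical domination principle [Lan]. Thoma [Tho] used a different maximum principle to bound correlation functions of Coulomb gases. We also use Herbst's argument, the sine-Gordon transformation, the Kirkwood–Salsburg equations and Hepp's sectors [Hep]. Proving that a perturbation series is asymptotic by Gaussian integration by parts is an idea found in [BFLLS].

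### 1.5 Outline of the proof

**The a priori bound.** Where the mean potential is low, Jensen's inequality forces an excess of particles. The maximum principle says that the potential is lowest where particles are missing. These two facts bound the mean potential from below. The bound is stable under small tilts of the measure, so it yields exponential moments. A second use of the maximum principle controls the other tail.

**The loop equations.** Insertion of a particle replaces the usual change of variables. The operator to invert is then $1+\mathsf U$, whose inverse is bounded on $L^\infty$, again by the maximum principle. No derivative is lost, which is why $\rho$ can be rough.

**The interpolation.** We vary $\beta$ with $\mu$ fixed. The dependence of $\mu_\theta$ on the potential is therefore never needed.

### 1.6 Notations and conventions

Constants $C$ may change from line to line, and $X\lesssim Y$ means $|X|\le CY$. We write $\mu(\phi)=\int\phi\,d\mu$, $Q[X]$ for an expectation under $Q$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. In Sections 2–5 points lie in $\Sigma$ unless stated otherwise. The parameter $\varepsilon$ is small, so $N$ is large.

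**Outline of the paper.** Sections 2 and 3 contain the estimates. Sections 4 and 5 prove Theorems 1.4 and 1.5. Section 6 proves Corollary 1.6 and Theorem 1.7, and Section 7 proves Theorem 1.8. Two auxiliary lemmas are in the appendices.

## 2 A priori bound on the potential

The formula $v(0)-v(x)=\beta c_s\int_0^{r^{-2}}(1-e^{-t|x|^2})t^{s/2-1}dt$ shows that $u$ is positive semidefinite. The definition of $\kappa$ gives
$$|u|\le2\kappa,\qquad 0\le b\le\kappa,\qquad -1\le f\le0,\qquad\int|f(x-y)|\,dn(y)\le\kappa .$$
Also $\int u(x,y)\,d\mu(y)=0$. For $M\le N$ define
$$Y_M=\int\exp\Big(-\frac12\sum_{i,j=1}^Mu(x_i,x_j)+\sum_{i=1}^M b(x_i)\Big)\prod_{i<j}\big(1+f(x_i-x_j)\big)\,d\mu^{\otimes M},$$
and let $P_M$ be the associated probability measure. Splitting $F_N$ shows that $P_N$ is the law of the gas and that
$$\log K_N=\frac N2v(0)-\frac12\int b\,dn+\log Y_N.\tag{2.1}$$
We write
$$h(x)=\sum_{j\le M}u(x,x_j),\qquad \Pi(x)=\prod_{j\le M}\big(1+f(x-x_j)\big).$$
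For every configuration, $\mu(h)=0$ and $\mu(1-\Pi)\le\mu(-\log\Pi)\le\varepsilon$.

### 2.1 The maximum principle

Suppose $\alpha=(d-s)/2\le1$. Away from $\xi=0$, the ratio $\hat v/(\beta\hat g)$ equals $\Gamma(\alpha,r^2|\xi|^2/4)/\Gamma(\alpha)$. This is $\mathbb E\,e^{-r^2|\xi|^2/(4B)}$, where $B$ has law $\mathrm{Beta}(\alpha,1-\alpha)$, and $B=1$ if $\alpha=1$. It is thus the Fourier transform of a mixture $p_r$ of centred Gaussian densities. We obtain
$$v=\beta\,g*p_r,\tag{2.2}$$
since the difference of the two sides vanishes at infinity and has Fourier support in $\{0\}$.

**Lemma 2.1.** *Let $s\ge d-2$. Let $\nu\in L^1\cap L^\infty$ be nonzero, with $\int\nu=0$, and compactly supported if $s=0$. Then*
$$\sup_{\mathbb R^d}v*\nu\le\sup_{\mathbb R^d}\beta g*\nu=\operatorname*{ess\,sup}_{\{\nu>0\}}\beta g*\nu .$$

*Proof.* The inequality follows from (2.2). The function $U=\beta g*\nu$ is continuous and vanishes at infinity. If the equality fails, choose $\operatorname{ess\,sup}_{\{\nu>0\}}U<T_1<T_2<\sup U$ with $0\notin[T_1,T_2]$.

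Let $\Phi$ be the projection onto $[T_1,T_2]$, and $\Psi=\Phi(U)-\Phi(0)$. Then $\Psi$ is continuous, compactly supported and nonzero, and $\int\Psi\nu=\int(\Phi(U)-T_1)\nu\le0$.

On the other hand $w*\nu=U-p_r*U$, and $\Phi$ is nondecreasing and $1$-Lipschitz. Symmetrizing gives
$$\int\Psi\,(w*\nu)\ge\frac12\iint p_r(x-y)\big(\Psi(x)-\Psi(y)\big)^2dx\,dy=\int(1-\hat p_r)|\hat\Psi|^2\frac{d\xi}{(2\pi)^d}.$$
Divide by $\int w$ and let $r\to0$. Fatou's lemma gives $\int\Psi\nu\ge c\int|\xi|^{d-s}|\hat\Psi|^2>0$, a contradiction. ∎

### 2.2 Exponential moments

**Proposition 2.2.** *There is $\delta\in(0,1/2]$, equal to $1/2$ in case (a), such that with $\eta=\varepsilon^\delta$,*
$$\boxed{P_M\big[e^{|h(x)|/(2\eta)}\big]\le C\qquad(x\in\Sigma,\ 3\le M\le N).}$$

*Proof.* Put $\hat h=h+\log\mu(e^{-h})$, so that $\mu(e^{-\hat h})=1$. Removing a particle changes $\hat h$ by at most $4\varepsilon$. Moving one changes it by at most $8\varepsilon$.

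Call $Q\propto e^BP_M$ a *$\tau$-tilt* if $B$ is symmetric and changes by at most $\tau$ when one particle moves. Let $\varrho$ be the density of $x_1$ under $Q$ with respect to $\mu$. A prime denotes a quantity built from $X'=(x_2,\dots,x_M)$. Conditioning on $X'$ gives
$$\varrho(y)=Q\left[\frac{e^{-\hat h'(y)+\omega(y)}\,\Pi'(y)}{\mu(e^{-\hat h'+\omega}\,\Pi')}\right],\qquad\omega(y)=B(y,X')+b(y)-\tfrac12u(y,y).\tag{2.3}$$
The oscillation of $\omega$ is at most $\tau+2\varepsilon$. Steps 1–4 treat case (a), with $\lambda=\varepsilon^{-1/2}$.

**Step 1: the mean.** We claim that every $\tau$-tilt with $M\ge2$ satisfies $Q[\hat h(x)]\ge-\tau-7\varepsilon$.

Let $\nu=(M-1)(\varrho-1)\rho$. Then $Q[\hat h']=v*\nu+c$ for a constant $c$, and $Q[-\log\Pi']\le w*\nu+\varepsilon$. Use $\mu(e^{-\hat h'}\Pi')\le1$ and Jensen's inequality in (2.3):
$$\log\varrho\ge-\tau-3\varepsilon-(\beta g*\nu+c).$$
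Hence $\beta g*\nu+c\ge-\tau-3\varepsilon$ wherever $\varrho\le1$. Lemma 2.1, applied to $-\nu$, gives $v*\nu+c\ge-\tau-3\varepsilon$ everywhere. This is immediate if $\nu=0$. Restoring $x_1$ costs $4\varepsilon$.

**Step 2: the lower tail.** Tilting $Q$ further by $e^{-t\hat h(x)}$ produces a $(\tau+8t\varepsilon)$-tilt. By Step 1,
$$\partial_t\log Q[e^{-t\hat h(x)}]\le\tau+8t\varepsilon+7\varepsilon .$$
Integrate up to $t=\lambda$, and use $(e^z-1)_+\le e^{\lambda z}/\lambda$. For $\tau\lesssim\sqrt\varepsilon$ we get
$$Q[e^{-\lambda\hat h(x)}]\le C,\qquad Q\big[(e^{-\hat h(x)}-1)_+\big]\le C\sqrt\varepsilon.\tag{2.4}$$

**Step 3: the density.** We claim that, for $\tau\lesssim\sqrt\varepsilon$,
$$\varrho(y)\le Q\big[\min(1,e^{-\hat h(y)})\big]+C\sqrt\varepsilon.\tag{2.5}$$
Fix $x_*\in\Sigma$, and let $Q'\propto\mu(e^{-h'})e^{B(x_*,X')}P_{M-1}$. This is a $(\tau+4\varepsilon)$-tilt. The density of $Q$ with respect to $\mu\otimes Q'$ is proportional to $e^{-\hat h'(y)}\Pi'(y)(1+O(\sqrt\varepsilon))$. Moreover
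$$0\le1-\mu(e^{-\hat h'}\Pi')\le\mu(1-\Pi')+\mu\big((e^{-\hat h'}-1)_+\big),$$
and the right side has $Q'$-mean $O(\sqrt\varepsilon)$ by (2.4).

So the normalizing constant is $1+O(\sqrt\varepsilon)$, and the law of $X'$ under $Q$ is within $O(\sqrt\varepsilon)$ of $Q'$ in total variation. Therefore $\varrho(y)\le(1+C\sqrt\varepsilon)Q'[e^{-\hat h'(y)}]$. Use (2.4) to truncate at $1$, replace $Q'$ by $Q$, and restore $x_1$. This proves (2.5).

**Step 4: the upper tail.** Let $A=\sup_xP_M[e^{\lambda\hat h(x)}]$, which is finite. Choose $x_0$ with $A_0:=P_M[e^{\lambda\hat h(x_0)}]\ge A/2$. The measure $Q=A_0^{-1}e^{\lambda\hat h(x_0)}P_M$ is an $8\sqrt\varepsilon$-tilt.

Put $\nu=M(\varrho-1)\rho$, so that $Q[\hat h]-v*\nu$ is constant. By (2.5), $\varrho\le2$, hence $|w*\nu|\le\varepsilon$. Lemma 2.1 then provides a point $y$ such that
$$\varrho(y)\ge1\qquad\text{and}\qquad Q[D]\ge-2\varepsilon,\qquad\text{where }D=\hat h(y)-\hat h(x_0).$$
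If $\nu=0$, any $y$ with $\varrho(y)=1$ will do.

Since $Q[e^{\lambda D}]\le A/A_0\le2$, we have $Q[D_+]\le2/\lambda$, and thus $Q[|D|]\le C/\lambda$. The map $z\mapsto\min(1,e^{-z})$ is $1$-Lipschitz. So (2.5) and Hölder's inequality give
$$1\le\varrho(y)\le Q[e^{-\hat h(x_0)}]+C/\lambda\le A_0^{-1/\lambda}+C/\lambda .$$
Thus $A\le2(1-C/\lambda)^{-\lambda}$ is bounded. Together with (2.4), this gives $P_M[e^{\lambda|\hat h(x)|}]\le C$. Since $h=\hat h-\mu(\hat h)$, the Jensen and Cauchy–Schwarz inequalities finish case (a).

**Step 5: case (b).** Fix $q\in(1,2]$ with $qs<d$, and let $q'$ be its conjugate exponent. Then
$$Nu\ge-C,\qquad\sup_x\|Nu(x,\cdot)\|_{L^q(\mu)}\le C.\tag{2.6}$$
For $s>0$ this follows from $0\le v\le\beta g$. For $s=0$ we have $v/\beta=-\log(r+|x|)+O(1)$. In that case $u/\beta$ is the double centring of $v(x-y)/\beta+\log(1+|x|)+\log(1+|y|)$, which lies between $-C$ and $C+2\log(1+|y|)+\log(1+|x-y|^{-1})$.

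Let $Q\propto e^{th(x)}P_M$ with $|t|\le\varepsilon^{-1/2}$. We have $h'\ge-C$, and $\mu(e^{-h'}\Pi')\ge e^{-\varepsilon}$ by Jensen's inequality. So (2.3) gives $\varrho\le C$.

The logarithm of the unnormalized density of $Q$ with respect to $\mu^{\otimes M}$ is at most $3M\sqrt\varepsilon$, and its $\mu^{\otimes M}$-mean is at least $-2M\varepsilon$. The relative entropy of $Q$ is therefore at most $CM\sqrt\varepsilon$. Superadditivity and Pinsker's inequality give $\mu(|\varrho-1|)\lesssim\varepsilon^{1/4}$. By (2.6),
$$|Q[h(x)]|\lesssim\|\varrho-1\|_{L^{q'}(\mu)}\lesssim\varepsilon^{\delta},\qquad\delta=1/(4q').$$
Integrate in $t$ from $0$ to $\pm\varepsilon^{-\delta}$ to conclude. ∎

## 3 Control on the screened potential

**Lemma 3.1.** *We have $|\mathsf S_0|\le2\kappa$, $\int\mathsf S_0(x,y)\,dn(y)=0$, and*
$$\boxed{\int|\mathsf S_0(x,y)|\,dn(y)\le C.}$$
*In case (a) with $s>0$, the last bound holds for all $x\in\mathbb R^d$.*

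*Proof.* The first claim holds because $0\le\mathsf S_0\le u$ as positive semidefinite kernels. The second follows from $\mathsf U1=0$.

For $|\phi|\le1$, let $\phi_1=(1+\mathsf U)^{-1}(\phi-\mu(\phi))$. This function is bounded and has mean zero, and $\int\mathsf S_0(\cdot,y)\phi(y)\,dn(y)=\mathsf U\phi_1$. Let $X=\|\mathsf U\phi_1\|_\infty$, so that $\|\phi_1\|_\infty\le2+X$ on $\Sigma$.

In case (a), put $\nu=N\phi_1\rho$. On $\Sigma$ we have $\beta g*\nu=c+\phi-\phi_1+w*\nu$ for a constant $c$, and $\phi_1$ has the sign of $\nu$. Lemma 2.1, applied to $\pm\nu$, gives $|v*\nu-c|\le1+\kappa(2+X)$ on $\mathbb R^d$. Since $\mathsf U\phi_1=v*\nu-\mu(v*\nu)$, we get $X\le2+2\kappa(2+X)$. Thus $X\le6$ when $\kappa\le1/4$.

In case (b), $\|\phi_1\|_{L^2(\mu)}\le1$. Then (2.6) gives $X\lesssim\|\phi_1\|_{L^{q'}(\mu)}\le(2+X)^{1-2/q'}$, so $X$ is bounded. ∎

**Lemma 3.2.** *For a given number of roots, there are finitely many graphs of each order. A rooted graph with $l$ half-lines at its roots has order at least $l/2$ and amplitude $O(\varepsilon^{\operatorname{ord}G})$. An unrooted graph has amplitude $O(N\varepsilon^{\operatorname{ord}G})$.*

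*Proof.* Leave aside unrooted graphs with a single cluster, for which finiteness is clear. A rootless cluster contributes
$$\tfrac12\#\text{half-lines}+\#\text{marks}+\#\text{vertices}-2$$
to the order. It meets at least one half-line, so Definition 1.3 makes this contribution at least $1/2$. Hence $\operatorname{ord}G\ge(c+l)/2$. This bounds $c$, and then the size of $G$.

For a rooted graph, choose a spanning forest growing from the roots and made of $m-c$ bonds and $c$ lines. Bound the other bonds by $1$, the other lines by $2\varepsilon$, and the marks by $\varepsilon$. Integrate from the leaves. Each bond of the forest gives $\varepsilon$, and each of its lines gives $C$. For an unrooted graph, treat one vertex as a root and integrate it last. ∎

## 4 Asymptotic expansion of the correlation functions

### 4.1 Loop equations

Let $\varphi$ be $\mathrm i$ times a centred Gaussian field with covariance $u$. Let $\zeta$ and $\chi(x)$ be commuting symbols. Extend the Gaussian expectation $\mathsf E$ to the symbols $\chi$, independently of $\varphi$, by
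$$\mathsf E[\chi(y_1)\cdots\chi(y_m)]=\prod_ie^{b(y_i)}\prod_{i<j}\big(1+f(y_i-y_j)\big).$$

A *monomial* $F$ is a finite product of factors $\zeta$, $\chi(x)$, $\varphi(x)$ and $e^{t\varphi(x)}$ with $0\le t\le1$. Let $l(F)$ be the number of factors $\varphi(x)$. All estimates are uniform in the points and the parameters $t$, but depend on the number of factors.

Put $W(y)=\zeta\chi(y)e^{\varphi(y)}$. Define $\langle F\rangle$ as the coefficient of $\zeta^N$ in
$$\sum_M\frac1{M!}\int\mathsf E[F\,W(x_1)\cdots W(x_M)]\,dn^{\otimes M},$$
normalized so that $\langle1\rangle=1$. Then $R_p=\langle W(y_1)\cdots W(y_p)\rangle$.

If $F$ has $k$ factors $\zeta$ and $M=N-k$, the Gaussian shift formula gives
$$\langle F\rangle=\frac{N!}{M!\,N^k}\,\frac{Y_M}{Y_N}\,P_M[\hat F].\tag{4.1}$$
Here $\hat F$ is $\mathsf E[F]$ after the substitutions $\zeta\to1$, $\varphi\to\varphi-h$ and $\chi\to\Pi\chi$. Jensen's inequality gives $Y_{M+1}/Y_M\ge e^{-2\varepsilon}$, so the prefactor is bounded. Since $|e^{t\varphi}|=1$ and $0\le \Pi\le1$, Proposition 2.2 yields
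$$\|\hat F\|_{L^2(P_M)}\lesssim\eta^{l(F)},\qquad\langle F\rangle\lesssim\eta^{l(F)}.\tag{4.2}$$
In the same way, the $j$-particle marginal density of $P_M$ with respect to $\mu^{\otimes j}$ is at most $C\,P_{M-j}[e^{-\sum_i h(y_i)}]$, and so is bounded.

Let $D_z$ be the derivation with $D_z\varphi(x)=\mathsf S_0(z,x)$ and $D_z\zeta=D_z\chi=0$. Let $\pi_y(F)$ be the product of $1+f(y-y')$ over the factors $\chi(y')$ of $F$.

**Proposition 4.1 (Loop equations).** *For every monomial $F$,*
$$\langle\varphi(z)F\rangle+\langle D_zF\rangle+\int\mathsf S_0(z,y)\big\langle(W(y)-\varphi(y))F\big\rangle\,dn(y)=0,\tag{L1}$$
$$\frac1N\langle\zeta\partial_\zeta F\rangle+\int\big\langle(W(y)-1)F\big\rangle\,d\mu(y)=0,\tag{L2}$$
$$\langle\chi(y)F\rangle=e^{b(y)}\pi_y(F)\sum_{m\ge0}\frac1{m!}\int\Big\langle F\prod_{i=1}^mf(y-x_i)W(x_i)\Big\rangle\,dn^{\otimes m}.\tag{L3}$$
*Restricting the sum in (L3) to $m<p$ produces an error $O(\varepsilon^{p/2})$.*

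*Proof.* Let $D^u_z$ be defined like $D_z$, with $u$ in place of $\mathsf S_0$. Gaussian integration by parts gives
$$\langle\varphi(z)F\rangle+\langle D_z^uF\rangle+\int u(z,y)\langle W(y)F\rangle\,dn(y)=0.\tag{4.3}$$
Applying $(1+\mathsf U)^{-1}=1-\mathsf S_0$ in the variable $z$ gives (L1).

Equation (L2) says that $\int\langle W(y)F\rangle\,dn(y)=(N-k)\langle F\rangle$, which is clear from the definition. Equation (L3) comes from expanding $\Pi(y)$ over subsets of the particles.

Let $e_j$ be the $j$-th elementary symmetric function of the numbers $|f(y-x_i)|\in[0,1]$. By Bonferroni's inequality and (4.1), the truncation error is at most $CP_M[|\hat F|e_p]$. We have $e_p^2\le C\sum_{j=p}^{2p}e_j$, and the bound on marginals gives $P_M[e_j]\lesssim\varepsilon^j$. The Cauchy–Schwarz inequality and (4.2) conclude. ∎

### 4.2 The formal solution

Let $\hbar$ be a formal variable. Define $\mathsf E^\hbar$ by Wick's rule as follows.

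- The field $\varphi$ has covariance $-\hbar\mathsf S_0$.
- We have $\zeta=e^\vartheta$, where $\vartheta$ is independent of $\varphi$ and has variance $-\hbar/N$.
- The symbols $\chi$ are as before, with $(b,f)$ replaced by $(\hbar^2b,\hbar^3f)$.

The field $\psi=\varphi+\vartheta$ then has covariance $-\hbar\mathsf S$. Set
$$T=W-1-\psi-\tfrac12\psi^2,\qquad\mathcal R=\exp\Big(\hbar^{-1}\!\int T\,dn\Big),\qquad\langle F\rangle_\hbar=\frac{\mathsf E^\hbar[F\mathcal R]}{\mathsf E^\hbar[\mathcal R]} .$$

Expanding $\mathsf E^\hbar[\prod_i W(y_i)]$ produces all configurations of lines, bonds and marks, with the weights of Definition 1.3. Subtracting $1+\psi+\psi^2/2$ removes exactly the forbidden vertices. A graph carries the power
$$\deg G=\#\text{lines}+2\,\#\text{marks}+3\,\#\text{bonds}-m$$
of $\hbar$. Each non-root vertex contributes at least $1/2$ to this degree, so all the series are well defined. The exponential formula gives
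$$\log\mathsf E^\hbar[\mathcal R]=\sum_{G\text{ unrooted}}\hbar^{\deg G}\mathcal A(G).\tag{4.4}$$

Likewise, $\langle F\rangle_\hbar$ is a sum over rooted graphs with one root per factor of $F$. A factor $\varphi(x)$ has exactly one half-line. A line meeting a root carries $\mathsf S_0$ or $1/N$ in place of $\mathsf S$, possibly multiplied by parameters $t$. The proof of Lemma 3.2 applies unchanged.

Let $\langle F\rangle_J$ be the sum of the coefficients of degree at most $J$. Lemma 3.2 gives
$$\langle F\rangle_J\lesssim\varepsilon^{l(F)/2}.\tag{4.5}$$
It also shows that, for any $A$, every coefficient of sufficiently large degree is $O(\varepsilon^A)$.

**Lemma 4.2.** *Given $A$, take $p\ge 2A$ and then $J$ large. Then $\langle\cdot\rangle_J$ satisfies (L1), (L2), and (L3) restricted to $m<p$, with errors $O(\varepsilon^A)$.*

*Proof.* Wick's rule gives $\mathsf E^\hbar[\varphi(z)X]=-\hbar\,\mathsf E^\hbar[D_zX]$. Take $X=F\mathcal R$ and use $D_zT(y)=\mathsf S_0(z,y)(W-1-\psi)(y)$. Since $\int\mathsf S_0(z,y)\,dn(y)=0$, this is (L1) with $\hbar D_z$ in place of $D_z$.

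Integration by parts in $\vartheta$ gives
$$\langle\vartheta F\rangle_\hbar=-\frac\hbar N\langle\zeta\partial_\zeta F\rangle_\hbar-\int\big\langle(W-1-\varphi-\vartheta)(y)F\big\rangle_\hbar\,d\mu(y).$$
The terms in $\vartheta$ cancel, and $\int\varphi\,d\mu$ has zero covariance. This is (L2) with $\hbar/N$ in place of $1/N$.

Removing a factor $\chi(y)$ replaces $T(x)$ by $T(x)+\hbar^3f(y-x)W(x)$. This gives (L3) with $\hbar^2b$ in the exponential, $\hbar^3f$ in $\pi_y$, and $\hbar^2f$ in the integrals.

Now truncate these identities at degree $J$ and set $\hbar=1$. The terms with $m\ge p$, and the Taylor terms of $e^b$ of order at least $p$, are $O(\varepsilon^p)$. Every other discrepancy involves only coefficients of degree at least $J-C$, where $C$ does not depend on $J$. ∎

### 4.3 Comparison

**Proposition 4.3.** *For every monomial $F$ and every $A$, we have $\langle F\rangle-\langle F\rangle_J=O(\varepsilon^A)$ when $J$ is large enough.*

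*Proof.* Let $\Delta=\langle\cdot\rangle-\langle\cdot\rangle_J$. Write $X\prec Y$ if $X\lesssim Y$ for all large $J$. The functional $\Delta$ satisfies the loop equations up to arbitrarily high powers of $\varepsilon$, and $\varepsilon\le\eta^2$. We prove by induction on $j$ that
$$\Delta(F)\prec\eta^{l(F)+j}\quad\text{for all monomials }F.\tag{H$_j$}$$
The case $j=0$ follows from (4.2) and (4.5). Assume (H$_j$), and write $l=l(F)$.

Taylor's formula with integral remainder gives
$$\Delta\big((e^{t\varphi(y)}-1)F\big)\prec\eta^{l+j+1},\qquad\Delta\big((e^{\varphi(y)}-1-\varphi(y))F\big)\prec\eta^{l+j+2}.\tag{4.6}$$
In (L3) we have $e^b=1+O(\varepsilon)$, and every term with $m\ge1$ gains a factor $\varepsilon$. Hence
$$\Delta(\chi(y)F)-\pi_y(F)\Delta(F)\prec\eta^{l+j+2}.\tag{4.7}$$
These two estimates give $\Delta(W(y)F)-\pi_y(F)\Delta(\zeta F)\prec\eta^{l+j+1}$. Insert this in (L2), and use $\int\pi_y(F)\,d\mu(y)=1+O(\varepsilon)$ and $1/N\le\varepsilon$. We obtain
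$$\Delta((\zeta-1)F)\prec\eta^{l+j+1}.\tag{4.8}$$

By (4.6)–(4.8), it suffices to prove (H$_{j+1}$) for $F=\varphi(z_1)\cdots\varphi(z_l)$. We argue by induction on $l$, starting from $\Delta(1)=0$.

Write $F=\varphi(z)F'$ and apply (L1). The induction on $l$ gives $\Delta(D_zF')\prec\varepsilon\,\eta^{l+j-1}$. In the integral, $W-\varphi$ may be replaced by
$$W-\zeta-\varphi=\zeta(\chi-1)e^\varphi+\zeta(e^\varphi-1-\varphi)+(\zeta-1)\varphi,$$
because $\int\mathsf S_0(z,y)\,dn(y)=0$. Multiply the three terms by $F'$, which has $l-1$ factors and no $\chi$. By (4.7), (4.6) and (4.8) respectively, each contributes $\prec\eta^{l+j+1}$. Lemma 3.1 bounds the integral over $y$. ∎

Taking $F=W(y_1)\cdots W(y_p)$ and discarding the graphs of order greater than $L$ proves **Theorem 1.4**.

## 5 Proof of Theorem 1.5

Replace $\beta$ by $t\beta$, $0<t\le1$, keeping $\mu,r,N$ fixed. Then $u,w,b$ are multiplied by $t$, and all previous results hold with $\varepsilon_t=t\kappa+1/N$.

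Differentiate $Y_N$ and use (4.3) with $F=W(z)$:
$$t\partial_t\log Y_N=\frac12\int\langle\varphi W\rangle\,dn+\int b\,\langle W\rangle\,dn-\frac12\iint w(x-y)\langle W(x)W(y)\rangle\,dn\,dn.\tag{5.1}$$

We next differentiate (4.4). As operators, $t\partial_t\mathsf S_0=\mathsf S_0-\mathsf S_0^2$. By Gaussian differentiation and Wick's rule, the variation of the covariance contributes the following to $t\partial_t\mathsf E^\hbar[\mathcal R]$:
$$\frac12\int\mathsf E^\hbar\Big[\varphi(x)\big(\hbar^{-1}(W-1-\psi)(x)\,\mathcal R-D_x\mathcal R\big)\Big]dn(x).$$
Another use of Wick's rule gives $-\mathsf E^\hbar[\varphi(x)D_x\mathcal R]=\mathsf E^\hbar[(\hbar^{-1}\varphi(x)^2+\mathsf S_0(x,x))\mathcal R]$. We also have $t\partial_t\log\det(1+\mathsf U)=\operatorname{tr}\mathsf S_0$ and $t\partial_tf=-w(1+f)$. Adding the variations of $b$ and $f$, we find
$$t\partial_t\Big(\log\mathsf E^\hbar[\mathcal R]-\tfrac12\log\det(1+\mathsf U)\Big)=\frac1{2\hbar}\int\langle\varphi W\rangle_\hbar\, dn+\hbar\int b\langle W\rangle_\hbar\, dn-\frac\hbar2\iint w(1+f)H_\hbar\, dn\,dn .$$
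Here $H_\hbar(x,y)$ is the sum over graphs rooted at $x,y$ with no bond between the roots. Thus $\langle W(x)W(y)\rangle_\hbar=(1+\hbar^3f)H_\hbar$.

Truncate at a large degree $J$ and set $\hbar=1$. Up to coefficients of large degree, the right side becomes that of (5.1) with $\langle\cdot\rangle_J$ in place of $\langle\cdot\rangle$. Define
$$\mathfrak R(t)=\log Y_N+\tfrac12\log\det(1+\mathsf U)-\sum_{\deg G\le J}\mathcal A(G).$$
Fix $A\geq2$. For $J$ large, Proposition 4.3 gives $t\,\mathfrak R'(t)\lesssim N\varepsilon_t^A$. With $t_0=N^{-A-2}$, it follows that
$$\mathfrak R(1)-\mathfrak R(t_0)\lesssim N(\kappa^A+N^{-A}\log N)\lesssim N\varepsilon^{A-1}.$$

At $t=t_0$, the quantities $|u|$, $|\mathsf S_0|$, $b$ and $w*n$ are at most $2t_0$. Therefore $\log Y_N$, the log-determinant, and all graphs with a bond or a mark are $O(Nt_0)$.

In the remaining graphs, $\mathsf S=N^{-1}(1+O(Nt_0))$. With $\mathsf S=1/N$, these graphs form the Laplace expansion of
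$$\log\Big(\sqrt{\tfrac N{2\pi}}\int_{-\pi}^\pi e^{N(e^{\mathrm ix}-1-\mathrm ix)}dx\Big)=\log\frac{\sqrt{2\pi N}\,N^N}{N!\,e^N}.$$
Hence $\mathfrak R(t_0)=\log\big(N!\,e^N/(N^N\sqrt{2\pi N})\big)+O(N^{-A})$.

Take $A=L+2$, use (2.1), and discard the graphs of order greater than $L$ by Lemma 3.2. ∎

## 6 Expansions for confined gases

**Corollary 1.6** follows from Theorem 1.5 and Lemma A.1.

### 6.1 Proof of Theorem 1.7 (i)

By Lemma A.1, we may take for $\mu$ the measure $\mu_\theta$ conditioned on the ball of radius $N^{3/a}$. Let $r=N^{-A}$, with $A$ large in terms of $L$. Then $\varepsilon\lesssim N^{-1}\log N$. The integral $\int b\,dn$, and every graph with a bond or a mark, is $O(Nr^d)$ and so is negligible.

Fix $p\ge2$. The kernel $Nu$, extended by zero, differs from $\mathsf K$ by $O(r^{d/p})$ in $L^p(\mu_\theta^{\otimes2})$. On the diagonal, $Nu(x,x)-Nv(0)$ differs from $\mathsf K(x,x)$ by $O(r^{d/p})$ in $L^p(\mu)$. Now
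$$N\mathsf S(x,y)=1+Nu(x,y)-\big\langle Nu(x,\cdot),(1+\mathsf U)^{-1}Nu(y,\cdot)\big\rangle_{L^2(\mu)},$$
and the map $\mathsf U\mapsto(1+\mathsf U)^{-1}$ is Lipschitz on nonnegative operators. So the same two estimates hold for $N\mathsf S$ and $\mathsf s$.

Since $\operatorname{tr}\mathsf U=Nv(0)-N\iint v\,d\mu\,d\mu$, the first two terms of $\mathcal D$ sum to $c_0+O(r^{d/2})$. Apply Hölder's inequality to each graph, and Stirling's series to the last term of $\mathcal D$:
$$\log K_N=\sum_{k<L}N^{-k}Q_k\big(Nv(0)\big)+O\big(N^{-L}(\log N)^{L+1}\big).$$
The $Q_k$ are polynomials independent of $A$, and $Q_k(0)=c_k$.

Finally $Nv(0)=\theta(A\log N+\gamma_E/2)$, while the left side does not depend on $A$. Comparing $A$ and $2A$ shows that each $Q_k$ is constant. As $L$ is arbitrary, the proof is complete. ∎

### 6.2 Proof of Theorem 1.7 (ii)

Let $\mu=\mu_\theta$, $\ell=\beta^{1/s}$ and $r=\ell^\sigma$ with $0<\sigma<1$. Then $\varepsilon\lesssim(\ell/r)^s+r^{d-s}$, a positive power of $\ell$. We use the function $q_r$ and the notion of *expandable* from Appendix B. We show that every term in Theorem 1.5 is expandable to every order.

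Let $\mathcal C^\tau$, $\tau\in\mathbb R$, be the Hölder–Zygmund spaces. The multiplier
$$\hat q_r(\xi)=c\int_{r^2}^1t^{(d-s)/2-1}e^{-t|\xi|^2/4}dt$$
is a symbol of order $s-d$, uniformly in $0\le r\le1$. Bootstrapping (1.1) therefore shows that $\rho$ is a Schwartz function.

We have $Nu(x,y)=\theta q_r(x-y)+k_r(x,y)$. Both $k_r$ and $b$ are smooth, and have expansions in $1$ and the powers $r^{d-s+2j}$, with all derivatives bounded. Writing $\mathsf U_r$ for $\mathsf U$, we deduce three facts, uniformly in $r$ and in $t\in[0,1]$.

1. The operator $\mathsf U_r$ maps $\mathcal C^\tau$ to $\mathcal C^{\tau+d-s}$.
2. The resolvent $(1+t\mathsf U_r)^{-1}$ is bounded on each $\mathcal C^\tau$. Indeed, it equals $\sum_{i<2j}(-t\mathsf U_r)^i+(t\mathsf U_r)^j(1+t\mathsf U_r)^{-1}(t\mathsf U_r)^j$. For large $j$, the middle resolvent is needed only on $L^2(\mu)$.
3. The difference $\mathsf U_r-\mathsf U_0$ expands in the powers $r^{d-s+2j}$ up to $O(r^A)$. The coefficients and remainder lose a number of derivatives that is bounded in terms of $A$.

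Expand $\mathsf U_r^J(1+t\mathsf U_r)^{-1}$ in $\mathsf U_r-\mathsf U_0$ by the resolvent identity. Stop once a term contains at least $A/(d-s)$ such factors. The total loss of derivatives is independent of $J$, whereas the other factors gain a number that tends to infinity with $J$.

Consequently, given $A$ and $p$, the kernel of $\mathsf U_r^J(1+t\mathsf U_r)^{-1}$ has an expansion up to $O(r^A)$ in $\mathcal C^p_b(\mathbb R^{2d})$ when $J$ is large. Its exponents lie in $\mathbb Z+s\mathbb Z$.

Consider an integral of a test function $\phi$ against edges $f$, edges $q_r$, and lines $N\mathsf S$. We claim that it is expandable to order $A$ if $\|\phi\|_p<\infty$ for $p$ large enough. We argue by induction on the number of lines. With no line, this is Lemma B.1. Otherwise, write one line as
$$N\mathsf S=1+\sum_{j=1}^{J-1}(-1)^{j-1}\mathsf U_r^j+(-1)^{J-1}\mathsf U_r^J(1+\mathsf U_r)^{-1},$$
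with kernels taken with respect to $\mu$.

Choose $J$ so large that the expansion of the last kernel can be absorbed into $\phi$, with the smoothness required by the integral with this line deleted. The other terms are chains of edges $q_r$ and smooth factors, so the induction hypothesis applies to them too. The remainders are harmless because $|q_r|+|N\mathsf S|\lesssim r^{-s}$. This proves the claim, and hence treats all graphs.

The determinant is handled in the same way, using
$$\log\det(1+\mathsf U)=\sum_{j=1}^{J-1}\frac{(-1)^{j-1}}j\operatorname{tr}\mathsf U^j+(-1)^{J-1}\int_0^1t^{J-1}\operatorname{tr}\big(\mathsf U^J(1+t\mathsf U)^{-1}\big)dt .$$
The other terms of $\mathcal D$ are plainly expandable, since $N=\theta\ell^{-s}$.

Thus $\log K_N$ has a complete expansion with exponents in $\mathbb G+\sigma\mathbb G$, where $\mathbb G=\mathbb Z+s\mathbb Z$. Such an expansion is unique, and $K_N$ does not depend on $\sigma$. Take $\sigma_1,\sigma_2$ with $1,\sigma_1,\sigma_2$ linearly independent over $\mathbb Q(s)$. It follows that all exponents lie in $\mathbb G$.

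Finally $\log K_N=O(N\varepsilon)=o(N)$, which gives $\gamma>-1$. ∎

## 7 Free energy of jellium

We rescale so that $\beta=\ell$ and $n_0=1/(4\pi\ell)$. Take $r=\ell^\sigma$ with $0<\sigma<1$, so that $\kappa\lesssim\ell/r+r^2$. Put
$$k=n_0\hat v=\frac{e^{-r^2|\xi|^2/4}}{|\xi|^2},\qquad n_0\hat{\mathsf S}_\infty=\frac k{1+k},\qquad H(k)=k-\log(1+k).$$
The function $\mathsf S_\infty$ is a Schwartz function. It satisfies $\mathsf S_\infty+n_0v*\mathsf S_\infty=v$ and $n_0\int\mathsf S_\infty=1$.

### 7.1 The thermodynamic limit

For any $y\in\mathbb R^3$, the function $\mathsf S(\cdot,y)$ is the unique bounded $\phi$ on $\Sigma$ such that $\int\phi\,dn=1$ and $\phi+v*(\phi n)-v(\cdot-y)$ is constant on $\Sigma$. Checking these two conditions gives
$$\mathsf S(x,y)-\mathsf S_\infty(x-y)=n_0\int_{\Sigma^c}\mathsf S(x,z)\,\mathsf S_\infty(z-y)\,dz .$$
By Lemma 3.1, both the supremum and the $L^1(n)$ norm in $x$ of this difference are at most $Cn_0\int_{\Sigma^c}|\mathsf S_\infty(z-y)|\,dz$. The average of that bound over $y\in\Sigma$ tends to zero.

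Replace the lines one at a time, using the tree estimate of Lemma 3.2 rooted at $y$. This shows that $\mathcal A(G)/N\to\mathcal A_\infty(G)$. The limit is the amplitude on $\mathbb R^3$ with lines $\mathsf S_\infty$, marks $b=n_0\int w$, and one vertex fixed at the origin.

The same argument at coupling $t\beta$ applies to $\log\det(1+\mathsf U)=\int_0^1\operatorname{tr}\mathsf S_0\,dt/t$. Dominated convergence is justified by $|\mathsf S_0|\le2t\kappa$. Theorem 1.5 now gives
$$-\mathfrak f=\frac1{2n_0}\int H(k)\frac{d\xi}{(2\pi)^3}-\frac b2+\sum_{\operatorname{ord}G\le L}\mathcal A_\infty(G)+O(\kappa^{L+1}).\tag{7.1}$$

### 7.2 Existence of the expansion

Let $\mathsf q=\hat q_r/4\pi=\frac14\int_{r^2}^1e^{-t|\xi|^2/4}dt$. Then
$$\frac k{1+k}=\sum_{j=1}^{J-1}(-1)^{j-1}\mathsf q^j+\frac{(-1)^{J-1}\mathsf q^J}{1+\mathsf q}+\frac{e^{-|\xi|^2/4}}{(|\xi|^2+e^{-r^2|\xi|^2/4})(1+\mathsf q)}.\tag{7.2}$$
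The last two terms are symbols of order $-2J$, uniformly in $r$. Each derivative in $r^2$ raises this order by at most $2$. For large $J$, their inverse Fourier transforms thus have Taylor expansions in $r^2$, to any given order, in any given norm $\|\cdot\|_p$.

Likewise, $\log(1+k)-\sum_{j<J}(-1)^{j-1}\mathsf q^j/j$ has a Taylor expansion in $r^2$ with values in $L^1$.

The induction of Section 6.2 now applies to (7.1). To make the test function decay, insert a Schwartz function of one vertex with integral $1$, and extract a factor $e^{-\langle x\rangle}$ from each edge $f$ or $q_r$. Comparing two values of $\sigma$ shows that the exponents are integers.

### 7.3 The first two terms

Take $\sigma=4/5$. It suffices to evaluate (7.1) up to $o(\ell^2)$.

**Loops and marks.** Let $\Phi(c)$ be the formal sum of the $\mathcal A_\infty(G)$, graded by order, with the value $c$ given to the marks. Then $\Phi'(c)$ is the sum over graphs with one root.

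Let $X$ be the part of this sum in which the root has exactly one half-line and nothing else. Delete the root and its line, and root the graph at the neighbouring vertex. This preserves the order. Since $n_0\int\mathsf S_\infty=1$, it gives $X=-(\Phi'-1-X)$. Hence $\Phi'=1$.

At $c=\mathsf S_\infty(0)/2$, loops and marks cancel at every vertex, except that the one-vertex graphs leave the value $c$. So $\Phi(b)$ equals $b$ plus the sum over graphs with no loop and no mark.

**Graphs with $m\ge3$ vertices.** A graph with two or more bonds is $O(r^4)$ by the tree estimate. Suppose there is at most one bond, so that there are at least $m-2$ lines.

Let $\Theta(x)=r(r+|x|)^{-1}\langle x\rangle^{-p}$ with $p$ large. By (7.2) with $J=2$, we have $|\mathsf S_\infty|\lesssim(\ell/r)\Theta$. Also $|f|\lesssim\Theta^3$.

Count the bond as a triple edge, and reduce all multiplicities to at most $3$. Every degree is still at least $3$, so at least $m+2$ edges remain. Keep a spanning tree and three further edges. These form a union of three forests; if the three further edges are parallel, first exchange one of them with a tree edge.

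The tree supplies decay at infinity. Hölder's inequality with exponent $3$ bounds the integral of these $m+2$ factors $\Theta$ by $Cr^{m+2}|\log r|^m$. Therefore
$$\mathcal A_\infty(G)\lesssim\ell^{1-m}(\ell/r)^{m-2}r^{m+2}|\log r|^m=\ell^{-1}r^4|\log r|^m=o(\ell^2).$$

**Graphs with two vertices.** Let $Z=w+\mathsf S_\infty$ and $E(t)=e^{-t}-1+t-t^2/2$. Up to $O(\kappa^{L+1})$, these graphs sum to
$$\frac{n_0}2\int\Big(e^{-Z}-1+\mathsf S_\infty-\frac{\mathsf S_\infty^2}2\Big)=\frac{n_0}2\int E(Z)-\frac b2+\frac{n_0}4\int(2w\mathsf S_\infty+w^2).$$
Put $\omega=n_0\hat w=|\xi|^{-2}-k$, so that $0\le\omega\le\min(r^2,|\xi|^{-2})$. Collecting terms and using Parseval's identity,
$$-\mathfrak f=\frac1{2n_0}\int\Big(H(k)+\omega H'(k)+\frac{\omega^2}2\Big)\frac{d\xi}{(2\pi)^3}+\frac{n_0}2\int E(Z)+o(\ell^2).$$

On the interval $[k,|\xi|^{-2}]$ we have $|1-H''|\lesssim\min(1,|\xi|^{-2})$. So the first term equals
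$$\frac1{2n_0}\int H(|\xi|^{-2})\frac{d\xi}{(2\pi)^3}+O(\ell r^3)=\frac\ell3+o(\ell^2).$$

The same bound gives $\|Z-Z_0\|_\infty\lesssim\ell r$, where $Z_0=\ell e^{-|x|}/|x|$. Since $|E'(t)|\lesssim t^2$ for $t\ge-1$, replacing $Z$ by $Z_0$ costs $O(r\ell^2)$. The Mellin representation of $E$ then gives
$$\frac{n_0}2\int E(Z_0)=\frac1{2\ell}\int_{\Re z=-5/2}\Gamma(z)\Gamma(z+3)(-z)^{-z-3}\ell^{-z}\frac{dz}{2\pi\mathrm i}.$$
Move the contour across the double pole at $z=-3$. The result is $\frac{\ell^2}{12}(\log3\ell+2\gamma_E-\frac{11}6)+o(\ell^2)$. This proves **Theorem 1.8**. ∎

## 8 Conclusion and open questions

The screened graph series is asymptotic to all orders for point charges in an arbitrary bounded background when $s\ge d-2$. At high temperature this extends to every $0\le s<d$.

The method has three limitations. For $s=0$ the small parameter is $\beta\log N$, so fixed $\beta$ is not reached. For $s<d-2$ the maximum principle fails, and we need $\theta$ to be bounded. At fixed coupling the remainder is of order $N$, so surface and constant terms are not visible. Removing these restrictions, and deciding whether the series is Borel summable, are natural next problems.

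## A Appendix: The thermal equilibrium measure

**Lemma A.1.** *Let $V$ satisfy Assumptions 1.1. The following hold uniformly in $\theta\ge\theta_0>0$.*

*(i) $\rho_\theta(x)\le\exp(C\theta-\theta|x|^a/2)$.*

*(ii) If $s\ge d-2$ and $V\in\mathcal C^2$, then $\rho_\theta\le C$.*

*(iii) If $s=0$, $\theta\le N$ and $\rho_\theta\le C$, conditioning $\mu_\theta$ on the ball of radius $N^{3/a}$ changes $\log K_N$ by $O(e^{-N})$.*

*Proof.* (i) Comparison with a fixed measure gives $\mathcal E_\theta(\mu_\theta)\le C\theta$. We also have
$$g(x-y)\ge-\log(1+|x|)-\log(1+|y|),\qquad\int\rho\log\rho\ge-\frac{\theta_0}4\int|x|^a\rho-C .$$
It follows that $\int|x|^ad\mu_\theta\le C$. Hence $U=g*\rho_\theta$ satisfies $U\ge-C-\log(1+|x|)$.

The average of $V+U$ over the unit ball is at most $C$. Jensen's inequality in (1.1) then gives $\lambda_\theta\le C\theta$, and (i) follows.

(ii) Let $x_0$ maximize $\rho_\theta$, so that it minimizes $V+U$. The bounds above give $|x_0|\le C$ and $U(x_0)\le C$. Use minimality for $|y|\le1$, and the lower bound on $U$ for $|y|\ge1$, to get
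$$2U(x_0)-U(x_0+y)-U(x_0-y)\le C\log(1+|y|^2).$$
Integrate against $p_r$. By (2.2) and Jensen's inequality,
$$\beta^{-1}w*\rho_\theta(x_0)\le C\,\mathbb E\log\big(1+dr^2/(2B)\big)\le Cr^{d-s}.$$
Divide by $r^{d-s}$ and let $r\to0$.

(iii) Outside the ball, $\rho_\theta\le e^{-cN^3-c|x|^a}$ for large $N$. The splitting with $r=1$ gives $e^{-\beta F_N}\le e^{CN^2}$, and Jensen's inequality gives $K_N\ge e^{-CN}$. So configurations that leave the ball are negligible. On the other configurations, conditioning changes $F_N$ by $O(e^{-c'N^3})$. ∎

## B Appendix: Asymptotics of graph integrals

Let $s>0$, $\beta=\ell^s$, $r=\ell^\sigma$ and $\mathbb G=\mathbb Z+s\mathbb Z$. With $\Omega(t)=\Gamma(s/2,t^2)/\Gamma(s/2)$, we have $w=(\ell/|x|)^s\Omega(|x|/r)$. The function $g_1=|x|^{-s}(1-\Omega(|x|))$ is smooth, and $v=\beta(g_1+q_r)$, where
$$q_r(x)=r^{-s}g_1(x/r)-g_1(x)=|x|^{-s}\big(\Omega(|x|)-\Omega(|x|/r)\big).$$

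A function of $\ell$ is *expandable to order $A$* if it is $O(\ell^A)$ plus a finite combination of terms $\ell^\gamma(\log\ell)^j$ with $\gamma\in\mathbb G+\sigma\mathbb G$. Set $\|\phi\|_p=\max_{|j|\le p}\sup\langle x\rangle^p|\partial^j\phi|$.

**Lemma B.1.** *For each edge $e=\{i,j\}$ of a finite multigraph, let $x_e=x_i-x_j$. Let $B_e$ be $f$ or $q_r$, possibly multiplied by $e^{\langle x\rangle}$. For every $A$ there is $p$ such that $\int\phi\prod_eB_e(x_e)\,dx$ is expandable to order $A$ whenever $\|\phi\|_p<\infty$.*

*Proof.* Loops give explicit constants, so we may ignore them. For each edge insert
$$1=\omega_1(x_e)+\int_0^1\omega_0(x_e/t_e)\,\frac{dt_e}{t_e}.$$
Here $\omega_0$ is smooth and supported in $\{1\le|x|\le2\}$, and $\omega_1$ is smooth and vanishes on the unit ball. The factors $\omega_1B_e$ are smooth in $(x,\ell^s,r)$, with bounded derivatives.

For the other edges, fix an ordering of the numbers $t_e,\ell,r,1$. Let $z_1,\dots,z_k\in(0,1]$ be the ratios of consecutive numbers. Build a spanning forest of these edges greedily, in order of increasing $t_e$. Take as coordinates one point per tree, and $y_e=x_e/t_e$ for the edges of the forest.

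Every other $x_e/t_e$ is a sum of terms $\pm(t_{e'}/t_e)y_{e'}$ with $t_{e'}\le t_e$. It is therefore polynomial in $z$ and $y$.

Call a function *regular* if it is smooth in these coordinates and in the variables $z_i,z_i^s$, up to $z_i=0$. Recall that $1\le|x_e|/t_e\le2$. If $t_e\le r$, then $\Omega(|x_e|/r)$ is regular and bounded below, because $g_1$ is smooth. If $t_e\ge r$, it is regular because $\Omega$ is flat at infinity.

It follows that $f(x_e)$ is regular; for $t_e\le\ell$ we use that $e^{-1/z}$ is flat at $0$. Likewise $q_r(x_e)$ is $\max(r,t_e)^{-s}$ times a regular function. Integrating over the spatial coordinates leaves
$$\prod_iz_i^{\gamma_i}\ \Psi(z_1,z_1^s,\dots,z_k,z_k^s),\qquad\gamma_i\in\mathbb G,\quad\Psi\in\mathcal C^p([0,1]^{2k}).$$

This must be integrated against $\prod dt_e/t_e$. The ratios below $\ell$ are free, and have $\gamma_i\ge d$ because of the Jacobian. The ratios between $\ell$ and $r$ have product $\ell/r$. The remaining ratios have product $r$.

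Extend $\Psi$ periodically and expand it in a Fourier series. For each mode, the integral is a constant times a product of two iterated multiplicative convolutions, evaluated at $\ell/r$ and at $r$. The functions being convolved have the form $z^\gamma e^{\mathrm i(\xi z+\xi'z^s)}$ on $(0,1]$.

Multiplicative convolution preserves expansions in $z^\gamma(\log z)^j$ with $\gamma\in\mathbb G$. Two power-logarithm terms are convolved explicitly. For such a term and a remainder, write $\int_z^1=\int_0^1-\int_0^z$. Two remainders $O(z^{A'})$ give $O(z^{A'}|\log z|)$.

All constants grow at most polynomially in the frequency, with a degree independent of $p$. For large $p$ the Fourier series can therefore be summed. ∎

## References

[Abe] R. Abe, Giant cluster expansion theory and its application to high temperature plasma, *Prog. Theor. Phys.* 22 (1959).

[AL] S. Albeverio, S. Liang, Asymptotic expansions for the Laplace approximations of sums of Banach space-valued random variables, *Ann. Probab.* 33 (2005).

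[AS] S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, *Ann. Probab.* 49 (2021).

[BF] D. Brydges, P. Federbush, Debye screening, *Commun. Math. Phys.* 73 (1980).

[BFLLS] J. Bricmont, J.-R. Fontaine, J. Lebowitz, E. Lieb, T. Spencer, Lattice systems with a continuous symmetry I, *Commun. Math. Phys.* 78 (1980).

[BG1] G. Borot, A. Guionnet, Asymptotic expansion of β matrix models in the one-cut regime, *Commun. Math. Phys.* 317 (2013).

[BG2] G. Borot, A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, *Forum Math. Sigma* 12 (2024).

[BL] J. Boursier, T. Leblé, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

[DG] C. Dworaczek Guera, Asymptotics of the partition function for β-ensembles at high temperature, arXiv:2405.04199.

[DGR] M. Delgadino, R. Gvalani, M. Rosenzweig, Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert–Schmidt regime, arXiv:2609.02743.

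[DH] P. Debye, E. Hückel, Zur Theorie der Elektrolyte, *Phys. Z.* 24 (1923).

[DJ] M. Duerinckx, P.-E. Jabin, Singular mean-field limits for fluctuations around equilibrium, arXiv:2605.28979.

[DLP] C. Dworaczek Guera, G. Lambert, L. Peilen, Mesoscopic transition for β-ensembles at intermediary temperature, arXiv:2609.25301.

[Hep] K. Hepp, Proof of the Bogoliubov–Parasiuk theorem on renormalization, *Commun. Math. Phys.* 2 (1966).

[Imb] J. Imbrie, Debye screening for jellium and other Coulomb systems, *Commun. Math. Phys.* 87 (1983).

[Ken] T. Kennedy, Debye–Hückel theory for charge symmetric Coulomb systems, *Commun. Math. Phys.* 92 (1983).

[Lam] G. Lambert, Poisson statistics for Gibbs measures at high temperature, *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021).

[Lan] N. Landkof, *Foundations of Modern Potential Theory*, Springer, 1972.

[LN] E. Lieb, H. Narnhofer, The thermodynamic limit for jellium, *J. Stat. Phys.* 12 (1975).

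[LS] T. Leblé, S. Serfaty, Large deviation principle for empirical fields of log and Riesz gases, *Invent. Math.* 210 (2017).

[May] J. Mayer, The theory of ionic solutions, *J. Chem. Phys.* 18 (1950).

[Mee] E. Meeron, Theory of potentials of average force and radial distribution functions in ionic solutions, *J. Chem. Phys.* 28 (1958).

[Ser1] S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).

[Ser2] S. Serfaty, Lectures on Coulomb and Riesz gases, arXiv:2407.21194.

[Tho] E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.

[WZ] Z. Wang, X. Zhao, Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures, arXiv:2609.00867.
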